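\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Three-Dimensional Quasi-Einstein Metrics]{Three-dimensional quasi-Einstein metrics with large dimensional parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
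\keywords{quasi-Einstein, Einstein warped product, gradient Ricci soliton, curvature pinching, smooth metric measure space}
\subjclass[2020]{Primary 53C25; Secondary 53C24, 53E20}

\begin{abstract}
Three-dimensional shrinking Ricci solitons are classified, whereas their finite-dimensional counterparts, the $m$-quasi-Einstein metrics, include the infinite families of B\"ohm when $m$ is small. In this article we classify all compact three-dimensional quasi-Einstein manifolds, with or without boundary, for every sufficiently large $m$: they are the space forms, the hemisphere, and the quotients of a cylinder. No assumption is made on symmetry, curvature, volume or topology. In particular, an Einstein warped product with closed three-dimensional base and high-dimensional fiber is a Riemannian product. The proof rests on a sharp pinching estimate of Hamilton--Ivey type which holds for all $m>1$.
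\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

A smooth metric measure space (SMMS) $(M^n,g,v^m\dvol)$ is quasi-Einstein if
\begin{equation}
\label{eqn:qe}
\Ric_\phi^m:=\Ric-mv^{-1}\nabla^2v=\lambda g
\end{equation}
for some constant $\lambda$, where $v^m=e^{-\phi}$. For integers $m\geq2$ these spaces are the bases of Einstein warped products with $m$-dimensional fiber, and for $m=\infty$ they are the gradient Ricci solitons. Case~\cite{Case} proposed treating $m$ as a continuous parameter joining the two theories, and exhibited several standard solitons as limits of quasi-Einstein metrics. One would like to know whether the same is true of the classification theorems: does the rigidity of shrinking solitons already hold at finite $m$?

In dimension two it does, since closed quasi-Einstein surfaces are trivial for every $m>0$~\cite{CSW}. In dimension three the two theories look very different. Closed shrinking solitons have constant curvature by the work of Hamilton and Ivey~\cite{Hamilton95,Ivey}, and the complete ones are quotients of $S^3$, $S^2\times\bR$ or $\bR^3$~\cite{Perelman2,NiWallach,CCZ}. On the other hand, for $2\leq m\leq6$ B\"ohm~\cite{Bohm} found infinitely many nontrivial solutions of~\eqref{eqn:qe} on $S^3$ and on the three-ball. Further solutions on the ball have recently been found for $7\leq m\leq 10$~\cite{NienhausWink,BH,Wang}. To our knowledge, the existing classification results at finite $m$ all impose a further condition, such as local conformal flatness~\cite{CMMR,HPW}, Bach flatness~\cite{ChenHe}, or constant scalar curvature~\cite{HPW2,CRZ}.

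Our main result is that the soliton classification holds, with no further condition, as soon as $m$ is large.

\begin{thm}
\label{thm:main}
There is a constant $m_0$ with the following property. Let $(M^3,g,v^m\dvol)$ be a compact quasi-Einstein SMMS, possibly with boundary $\partial M=v^{-1}(0)$, such that $m_0\leq m<\infty$. Then one of the following holds.
\begin{enumerate}
\item $v$ is constant and $g$ has constant curvature.
\item $\lambda>0$, $M$ is a hemisphere of curvature $\frac{\lambda}{m+2}$, and $v$ is a multiple of $\cos\bigl(\sqrt{\lambda/(m+2)}\,r\bigr)$, where $r$ is the distance from the pole.
\item $\lambda>0$ and $M$ is a finite quotient of $S^2\times[-\ell,\ell]$, where $S^2$ has curvature $\lambda$, $\ell=\frac\pi2\sqrt{m/\lambda}$, and $v$ is a multiple of $\cos\bigl(\sqrt{\lambda/m}\,t\bigr)$.
\end{enumerate}
\end{thm}

For $\lambda>0$ these spaces converge as $m\to\infty$ to the spherical, Gaussian and cylindrical shrinkers, respectively. Since a complete quasi-Einstein SMMS with $\lambda>0$ and $0<m<\infty$ is compact~\cite{Qian,HPW}, Theorem~\ref{thm:main} is the exact analogue of the classification of complete shrinkers. It has the following consequence for Einstein metrics.

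\begin{cor}
\label{cor:einstein}
Let $m\geq m_0$ be an integer.
\begin{enumerate}
\item Every Einstein warped product $M^3\times_vF^m$ over a closed base is a Riemannian product.
\item Every Einstein metric on $S^{m+3}\subset\bR^{m+1}\times\bR^3$ which is invariant under $SO(m+1)$ is round.
\end{enumerate}
\end{cor}

The examples above show that $m_0>10$. Our constant comes from an argument by contradiction and is not explicit.

The proof begins with two results which hold for all $m>1$. Let $R$ be the scalar curvature, and let $K_1\geq K_2\geq K_3$ be the sectional curvatures of the planes orthogonal to the eigenvectors of $\Ric$. Call a compact quasi-Einstein SMMS \emph{exceptional} if it is not listed in Theorem~\ref{thm:main}.

\begin{thm}
\label{thm:pinching}
Every compact three-dimensional quasi-Einstein SMMS with $m>1$ and $\lambda>0$ satisfies
\[ K_3\geq\frac{2\lambda-R}{2(m-1)} . \]
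\end{thm}

\begin{thm}
\label{thm:gap}
Every exceptional three-dimensional quasi-Einstein SMMS with $m>1$ satisfies
\[ \min_MK_3<\frac{\lambda}{m+2}<\max_MK_2 . \]
\end{thm}

Equality holds in Theorem~\ref{thm:pinching} on the hemisphere and the cylinder. As $m\to\infty$ it becomes the nonnegativity of the sectional curvature of a shrinker, which comes from the Hamilton--Ivey estimate.

Theorem~\ref{thm:main} does not follow from the soliton classification by passing to a limit. A limit sees only the region near the maximum of $v$, and \emph{a priori} that region may collapse. Moreover, for every $m$ there is a solution with two cone points whose limit is the cylinder (Example~\ref{ex:cone}). The real task is to show that for large $m$ there is no smooth solution of this kind. We will show that the two inequalities of Theorem~\ref{thm:gap} can both be detected near the maximum of $v$, and that there they contradict a Liouville theorem on the cylinder.

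This article is organized as follows.

In Section~\ref{sec:background}, we fix conventions and state the results which we quote.

In Section~\ref{sec:codazzi}, we encode the curvature in a Codazzi tensor and derive differential inequalities for its eigenvalues.

In Section~\ref{sec:pinching}, we prove Theorem~\ref{thm:pinching} and Theorem~\ref{thm:gap}.

In Section~\ref{sec:limits}, we prove a noncollapsing estimate which is uniform in $m$, and identify the limits of exceptional spaces.

In Section~\ref{sec:proof}, we prove Theorem~\ref{thm:main}.

In Section~\ref{sec:examples}, we deduce Corollary~\ref{cor:einstein} and discuss the examples which constrain our results.

\section{Background}
\label{sec:background}

\subsection{Quasi-Einstein SMMS with Boundary}

All manifolds are connected, and $m>1$ is a real number.

\begin{defn}
A \emph{compact quasi-Einstein SMMS} consists of a compact Riemannian manifold $(M,g)$ and a function $v\in C^\infty(M)$ which is positive and satisfies~\eqref{eqn:qe} in the interior, and which has $v=0$ and $dv\neq0$ on $\partial M$.
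\end{defn}

The boundary is totally geodesic, as $\nabla^2v$ vanishes there. By~\cite{KimKim} (see also~\cite{Case}), there is a \emph{characteristic constant} $\mu$ such that
\begin{equation}
\label{eqn:mu}
v\Delta v+(m-1)|\nabla v|^2+\lambda v^2=\mu .
\end{equation}
If $M$ is closed and $\lambda\leq0$, then $v$ is constant~\cite{KimKim}. If $\partial M\neq\emptyset$, then evaluating~\eqref{eqn:mu} on $\partial M$ and at the maximum of $v$ gives $\mu>0$ and $\lambda>0$. If $M$ is closed and $\lambda>0$, then evaluating at the minimum of $v$ gives $\mu>0$. We therefore assume from now on that $\lambda,\mu>0$.

\subsection{Results from the Literature}

We will use the following facts.
\begin{enumerate}
\item[(R1)] A solution of~\eqref{eqn:qe} on a closed surface with $m>0$ has $v$ constant~\cite{CSW}.
\item[(R2)] A connected, not necessarily complete, three-dimensional Ricci soliton with nonnegative sectional curvature is either flat, or positively curved, or locally the product of a line and a positively curved surface. This is Hamilton's strong maximum principle~\cite{Hamilton86}.
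\item[(R3)] A complete three-dimensional gradient shrinking soliton is a finite quotient of $S^3$, $S^2\times\bR$ or $\bR^3$~\cite{Perelman2,NiWallach,CCZ}.
\item[(R4)] A complete nonflat three-dimensional steady gradient soliton which is noncollapsed at all scales is the Bryant soliton~\cite{Brendle}. Its sectional curvatures are positive and bounded below by a multiple of $r^{-2}$ at infinity, and the potential $\phi$ with $\Ric+\nabla^2\phi=0$ tends to $-\infty$ linearly in $r$ (see~\cite[Chapter~1]{Chow}).
\item[(R5)] On an essentially nonbranching $CD(1,N)$ space with $N>2$ and measure $\nu$, every Lipschitz function $F$ satisfies the sharp Sobolev inequality~\cite{CM}
\[ \int\Bigl(\tfrac{4(N-1)}{N-2}|\nabla F|^2+NF^2\Bigr)d\nu\geq N\Bigl(\int d\nu\Bigr)^{\frac2N}\Bigl(\int|F|^{\frac{2N}{N-2}}d\nu\Bigr)^{\frac{N-2}N}. \]
\end{enumerate}

\section{The Codazzi Tensor of a Quasi-Einstein SMMS}
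\label{sec:codazzi}

Let $(M^3,g,v^m\dvol)$ be a compact quasi-Einstein SMMS. We identify symmetric tensors with endomorphisms, and scalars with multiples of the identity. Set
\[ \tau=m+2,\quad c=\frac\lambda\tau,\quad \xi=\nabla\log v,\quad S=-\frac{\nabla^2v}{v}=\frac{\lambda-\Ric}m,\quad \kappa=\frac{R-6c}{m(m-1)} . \]
Then $\tr S=3c-(m-1)\kappa$ and $\nabla\xi=-S-\xi\otimes\xi$, and~\eqref{eqn:mu} becomes
\begin{equation}
\label{eqn:first_integral}
\kappa+c+|\xi|^2=\frac{\mu}{(m-1)v^2} .
\end{equation}

\subsection{The Scalar Curvature}

The formula of Case, Shu and Wei~\cite{CSW} for $\Delta R$ reads
\begin{equation}
\label{eqn:kappa}
\Delta\kappa+\tau\lp\xi,\nabla\kappa\rp=2\lambda\kappa-2(m-1)\kappa^2-2|S-c|^2 .
\end{equation}
The next lemma is essentially in~\cite{CSW,HPW2}. We include the proof because we need the strict inequality on the boundary.

\begin{lem}
Either $M$ is the hemisphere of Theorem~\ref{thm:main}, or $\kappa>0$ on all of $M$.
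\end{lem}

\begin{proof}
Multiplying~\eqref{eqn:kappa} by $v$ shows that $\partial_\nu\kappa=0$ on $\partial M$, where $\nu$ is the inward normal. Hence at any minimum of $\kappa$ we have $\nabla\kappa=0$ and $\nabla^2\kappa\geq0$. If the minimum lies on $\partial M$, then $\lp\xi,\nabla\kappa\rp$ tends to $\nabla^2\kappa(\nu,\nu)\geq0$ along the normal geodesic. In either case~\eqref{eqn:kappa} shows that the minimum is not negative.

By the strong maximum principle, $\kappa\equiv0$ or $\kappa>0$ in the interior. In the first case $\nabla^2v=-cvg$, so $M$ is the hemisphere~\cite{Reilly}. In the second case, the operator $\Delta+\tau\nabla_\xi-2\lambda$ is nonpositive on $\kappa$, and is positive on $v$ in a thin collar of $\partial M$. Thus $\kappa\geq\eps v$ in the collar for some $\eps>0$. A zero of $\kappa$ on $\partial M$ would then contradict $\partial_\nu\kappa=0$.
\end{proof}

From now on we assume that $\kappa>0$.

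\subsection{The Normalized Curvature}

\begin{defn}
The \emph{normalized curvature} of $(M^3,g,v^m\dvol)$ is the tensor
\[ H=m+2\kappa^{-1}(S-c) . \]
We denote its eigenvalues by $h_1\geq h_2\geq h_3$ and an orthonormal eigenbasis by $e_1,e_2,e_3$. We also write $b_i=h_i-1$, $p_i=\tau-h_i$ and $\eta=(H-1)\xi$.
\end{defn}

One has $\tr H=\tau$. The eigenvalues $s_i$ of $S$ and the curvatures $K_i$ of the planes $e_i^\perp$ are
\begin{equation}
\label{eqn:curvatures}
s_i=c+\frac\kappa2(h_i-m),\qquad K_i=c+\frac{m\kappa}2b_i .
\end{equation}
In these terms Theorem~\ref{thm:pinching} says that $H\geq0$, and Theorem~\ref{thm:gap} says that $b_3<0$ somewhere and $b_2>0$ somewhere. Differentiating~\eqref{eqn:first_integral} gives
\begin{equation}
\label{eqn:grad_kappa}
\nabla\log\kappa=(H-\tau)\xi .
\end{equation}
Multiplying by $v$, we see that $H\nu=\tau\nu$ on $\partial M$.

\begin{prop}
\label{prop:equation}
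The tensor $v^{m+1}\kappa H$ is Codazzi; that is,
\begin{equation}
\label{eqn:codazzi}
\nabla_iH_{jk}+\eta_iH_{jk}=\nabla_jH_{ik}+\eta_jH_{ik} .
\end{equation}
Moreover, with $\mL=\Delta+\nabla_{(2H-\tau-2)\xi}$,
\begin{equation}
\label{eqn:LH}
\mL H=Y+2\lp\eta,\xi\rp H-\tau(\eta\otimes\xi+\xi\otimes\eta),
\end{equation}
where $Y$ is diagonal in the basis $e_i$ and, for $\{i,j,l\}=\{1,2,3\}$,
\begin{equation}
\label{eqn:Y}
Y_i=-\kappa\bigl[h_ib_i(\tau-3h_i)+(m+h_i)(h_j-h_i)(h_l-h_i)\bigr] .
\end{equation}
\end{prop}

\begin{proof}
Let $i,j,l$ be distinct. Commuting derivatives in $\nabla^2v=-vS$ gives
\[ \nabla_iS_{jl}=\nabla_jS_{il},\qquad \nabla_iS_{jj}-\nabla_jS_{ij}=(K_l-s_j)\xi_i . \]
For $T=\kappa H=2(S-c)+m\kappa$, equations~\eqref{eqn:curvatures} and~\eqref{eqn:grad_kappa} turn the second identity into
\[ \nabla_iT_{jj}-\nabla_jT_{ij}=\kappa\bigl(mh_l-h_j+mh_i-m\tau\bigr)\xi_i=-(m+1)T_{jj}\xi_i . \]
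Thus $C=e^\psi H$ is Codazzi, where $e^\psi=v^{m+1}\kappa$. Since $\nabla\psi=\eta$, this is~\eqref{eqn:codazzi}.

Simons' identity for a Codazzi tensor gives $\Delta C=\nabla^2\tr C+e^\psi Q$, where $Q$ is diagonal with $Q_i=K_l(h_i-h_j)+K_j(h_i-h_l)$. Differentiating $\nabla\tr C=(\tau C-\tr C)\xi$ and using the Codazzi equation, we obtain
\[ \Delta C-\tau\nabla_\xi C=e^\psi\bigl[Q-\tau(H-1)S-\tau(\eta\otimes\xi+\xi\otimes\eta)\bigr] . \]
The trace of this equation is
\[ (\Delta-\tau\nabla_\xi)e^\psi=-e^\psi\Bigl(\sum_kb_ks_k+2\lp\eta,\xi\rp\Bigr) . \]
Together these yield~\eqref{eqn:LH} with $Y_i=Q_i-\tau b_is_i+h_i\sum_kb_ks_k$. On substituting~\eqref{eqn:curvatures}, the terms containing $c$ cancel and the rest is~\eqref{eqn:Y}.
\end{proof}

\begin{remark}
Equation~\eqref{eqn:codazzi} is a three-dimensional form of the integrability conditions studied in~\cite{HPW}. Its counterpart for solitons, that $e^{-\phi}(\Ric-\frac12Rg)$ is Codazzi, is due to Catino, Mantegazza and Mazzieri~\cite{CMM}.
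\end{remark}

We will apply the maximum principle with the following weights. Write $\sigma_2=h_1h_2+h_1h_3+h_2h_3$.

\begin{lem}
\label{lem:weight}
Let $G=\kappa^\alpha v^s$. Then $\nabla_k\log G=(s-\alpha p_k)\xi_k$, and
\[ \mL\log G-|\nabla\log G|^2=(2\alpha\tau-3s)c+\bigl(s(m-1)-\alpha(m\tau-\sigma_2)\bigr)\kappa+\sum_k\Gamma(p_k)\xi_k^2, \]
where $\Gamma(p)=s(m-1-2p)+\alpha(p^2+2p)-(s-\alpha p)^2$.
\end{lem}

\begin{proof}
The right hand side of~\eqref{eqn:kappa} equals $2\lambda\kappa-(m\tau-\sigma_2)\kappa^2$. Using this, \eqref{eqn:grad_kappa}, and the formula for $\nabla\xi$, we find
\begin{align*}
\mL\log\kappa&=2\lambda-(m\tau-\sigma_2)\kappa+\sum_k(p_k^2+2p_k)\xi_k^2,\\
\mL\log v&=(m-1)\kappa-3c+\sum_k(m-1-2p_k)\xi_k^2 .\qedhere
\end{align*}
\end{proof}

\subsection{Inequalities for the Eigenvalues}

Where $h_1$ is simple, let $H^\perp$ be the restriction of $H$ to the plane field $e_1^\perp$, which we equip with the induced connection. For $a,a'\in\{2,3\}$ one has $\nabla_kH^\perp_{aa'}=\nabla_kH_{aa'}$ and
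\begin{equation}
\label{eqn:block}
(\mL H^\perp)_{aa'}=(\mL H)_{aa'}-\Bigl(\frac1{h_1-h_a}+\frac1{h_1-h_{a'}}\Bigr)\sum_k\nabla_kH_{1a}\nabla_kH_{1a'} .
\end{equation}
Our treatment of multiple eigenvalues follows Brendle, Choi and Daskalopoulos~\cite{BCD}.

\begin{lem}
\label{lem:eigenvalue}
Let $i\in\{2,3\}$ and let $x$ be an interior point at which $h:=h_i<\tau/3$. Put $b=h-1$, $p=\tau-h$ and $\delta_j=h_j-h$. Let $u$ be a smooth function with $u(x)=h$, write $u_k=\nabla_ku(x)$, and for $j\neq i$ set
\begin{align}
J_j&=2hb_j\xi_j^2-\frac{2(u_j+hb_j\xi_j)^2}{\delta_j}\label{eqn:J1}\\
&=-2bh_j\xi_j^2-4\xi_ju_j-\frac{2(u_j+bh_j\xi_j)^2}{\delta_j},\label{eqn:J2}\\
I&=-2pb\,\xi_i^2-\frac{2(u_i-pb\,\xi_i)^2}{\tau-3h} .\notag
\end{align}
\begin{enumerate}
\item If $i=3$ and $u\leq h_3$ near $x$, then $\mL u\leq Y_3+J_1+J_2+I$ at $x$.
\item If $i=2$ and $u\geq h_2$ near $x$, then $\mL u\geq Y_2+J_1+J_3+I$ at $x$.
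\end{enumerate}
In both cases, if $\delta_j=0$ then the numerators in $J_j$ vanish, and the quotients are to be omitted.
\end{lem}

\begin{proof}
Suppose first that $h_i$ is simple. Then it is smooth near $x$, its gradient at $x$ is $\nabla u$, and by~\eqref{eqn:LH}
\[ \mL h_i=Y_i+\sum_{j\neq i}2hb_j\xi_j^2-2pb\,\xi_i^2-2\sum_{j\neq i}\sum_k\frac{(\nabla_kH_{ij})^2}{\delta_j} . \]
Let $j,l$ be the two indices other than $i$, and let $X_j=\nabla_jH_{ij}$. By~\eqref{eqn:codazzi},
\[ \nabla_iH_{ij}=u_j+hb_j\xi_j,\qquad X_j+X_l=pb\,\xi_i-u_i,\qquad \nabla_lH_{ij}=\nabla_jH_{il}=:z . \]
Note that $\delta_j+\delta_l=\tau-3h>0$. If $i=3$, then $\delta_j$ and $\delta_l$ are positive, so
\[ \frac{X_j^2}{\delta_j}+\frac{X_l^2}{\delta_l}\geq\frac{(X_j+X_l)^2}{\delta_j+\delta_l},\qquad \frac{z^2}{\delta_j}+\frac{z^2}{\delta_l}\geq0 . \]
If $i=2$, then $\delta_j\delta_l<0$ and both inequalities are reversed. This proves the lemma in this case. The equality of~\eqref{eqn:J1} and~\eqref{eqn:J2} follows from $hb_j=\delta_j+bh_j$.

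Otherwise $h_1>h_2=h_3$ at $x$. Then $H^\perp-u$ is semidefinite near $x$ and vanishes at $x$. Hence $\nabla_kH_{23}=0$ and $\nabla_kH_{ii}=u_k$, and $\mL(H^\perp-u)_{ii}$ has the required sign. By~\eqref{eqn:block}, the computation above applies with the terms containing $\nabla_kH_{23}$ omitted.
\end{proof}

\section{Curvature Pinching}
\label{sec:pinching}

\subsection{The Hamilton--Ivey Estimate}

An elliptic proof of Ivey's theorem was given by Eminenti, La~Nave and Mantegazza~\cite{ELM}. At finite $m$, the terms $J_j$ have the wrong sign when $0<h_j<1$. We overcome this with a weight.

\begin{proof}[Proof of Theorem~\ref{thm:pinching}]
On the hemisphere equality holds, so we may assume that $\kappa>0$. Let $\alpha=3/\tau\in(0,1)$ and $G=\kappa^\alpha v^2$. If $h_3<0$ somewhere, then $-h_3G$ attains a positive maximum at an interior point $x$. Put $h=h_3(x)=-t$.

The function $u=hG(x)/G$ touches $h_3$ from below, and $u_k=-h(2-\alpha p_k)\xi_k$. Dividing the inequality of Lemma~\ref{lem:eigenvalue} by $h<0$ gives
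\begin{equation}
\label{eqn:pinch}
0\geq\frac{Y_3+J_1+J_2+I}{h}+\mL\log G-|\nabla\log G|^2 .
\end{equation}
We show that the right hand side is positive. In Lemma~\ref{lem:weight} the coefficient of $c$ vanishes, the coefficient of $\kappa$ is $\alpha\sigma_2-\tau$, and
\[ \Gamma(p)=2\tau-10+(6\alpha-4)p+\alpha(1-\alpha)p^2 . \]

For $j=1,2$, formula~\eqref{eqn:J1} gives $J_j/h\geq2b_j\xi_j^2$. The coefficient of $\xi_j^2$ in~\eqref{eqn:pinch} is therefore at least
\[ 2b_j+\Gamma(p_j)=(1-\alpha)\Bigl(\tau+\frac{3h_j^2}\tau\Bigr)>0 . \]

Next, apply the inequality $X^2/\delta\geq-2X\xi_3-\delta\xi_3^2$ with $X=pb\,\xi_3-u_3$ and $\delta=\tau-3h=p-2h$. It gives $I/h\geq(2p+4-4\alpha p)\xi_3^2$. The coefficient of $\xi_3^2$ is therefore at least
\[ 2p+4-4\alpha p+\Gamma(p)=(1-\alpha)\Bigl(2\tau-2p+\frac{3p^2}\tau\Bigr)>0 . \]

Finally, let $D=\delta_1\delta_2$. Then $0\leq D\leq\frac14(\tau+3t)^2$ and $\sigma_2=h(2\tau-3h)+D$. The coefficient of $\kappa$ is
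\[ \frac{Y_3}{\kappa h}+\alpha\sigma_2-\tau=(1-\alpha)t(\tau+3t)+D\Bigl(\frac mt-(1-\alpha)\Bigr) . \]
This is affine in $D$ and positive at $D=0$. At the other endpoint it equals
\[ \frac{\tau+3t}4\Bigl((1-\alpha)t+\frac{m\tau}t+2m+1\Bigr)>0 . \]
This contradicts~\eqref{eqn:pinch}, and so $H\geq0$. By~\eqref{eqn:curvatures}, $K_3\geq c-\frac{m\kappa}2=\frac{2\lambda-R}{2(m-1)}$.
\end{proof}

In particular $0\leq H\leq\tau$, and $(h_1,h_2,h_3)=(\tau,0,0)$ on $\partial M$.

\subsection{Characterizations of the Model Spaces}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We begin with two observations.

First, if $M$ is closed, then $S\leq0$ at a minimum point $z$ of $v$. By~\eqref{eqn:curvatures} we have $h_1(z)<m$, and hence $h_2(z)>1$.

Second, near an interior zero of $b_3$, Lemma~\ref{lem:eigenvalue} with~\eqref{eqn:Y} and~\eqref{eqn:J2} gives $\mL u\leq C(|b_3|+|\nabla u|)$ for every $u$ touching $h_3$ from below. Likewise, near an interior zero of $b_2$ we have $\mL u\geq-C(|b_2|+|\nabla u|)$ for every $u$ touching $h_2$ from above; here we use that $|\nabla u|$ is bounded by the Lipschitz constant of $h_2$. Hopf's strong maximum principle uses only comparison with smooth barriers. It therefore applies to $b_3$ if $b_3\geq0$, and to $b_2$ if $b_2\leq0$.

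\emph{Suppose that $b_3\geq0$ on $M$.} Then $M$ is closed. If $b_3$ has a zero, then $b_3\equiv0$, and Lemma~\ref{lem:eigenvalue} with $u=1$ gives $0\leq Y_3(z)=-\kappa(m+1)b_1b_2<0$. Thus $h_3>1$ everywhere.

If $\min h_3<\tau/3$, take $u$ to be this minimum. At the point where it is attained we have $Y_3<0$ and $J_1,J_2,I\leq0$, which contradicts Lemma~\ref{lem:eigenvalue}. Hence $H=\tau/3$. So $g$ has constant curvature, $\kappa$ is constant, and $\xi=0$ by~\eqref{eqn:grad_kappa}. This is case (1) of Theorem~\ref{thm:main}.

\emph{Suppose that $b_2\leq0$ on $M$.} Then $\partial M\neq\emptyset$. Since $b_2=-1$ on $\partial M$, we have $b_2<0$ everywhere. Assume that $h=\max h_2$ is positive. It is then attained in the interior, and we take $u=h\in(0,1)$. At that point $Y_2>0$ by~\eqref{eqn:Y}, and $J_3\geq0$ by~\eqref{eqn:J2}. Moreover,
\[ J_1=\frac{2hh_1b_1(1-h)}{h_1-h}\,\xi_1^2\geq0,\qquad I=\frac{2ph(1-h)(p-2)}{\tau-3h}\,\xi_2^2\geq0 . \]
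This contradicts Lemma~\ref{lem:eigenvalue}. Hence $H=\tau\,e_1\otimes e_1$.

Now~\eqref{eqn:codazzi} says that $\nabla_ae_1=0$ for $a\perp e_1$, and that $-\nabla_{e_1}e_1$ is the component of $\xi$ orthogonal to $e_1$. Thus $e_1^\perp$ is tangent to a totally geodesic foliation, and the components of $\partial M$ are leaves. The leaves are complete and have curvature $K_1\geq c$, so they are closed. By~\eqref{eqn:curvatures},
\[ K_1+(m+1)s_2=\lambda,\qquad s_2=s_3 . \]
Hence each interior leaf satisfies~\eqref{eqn:qe} with parameter $m+1$. By (R1), $v$ is constant on the leaves. It follows that $e_1$ is parallel, $K_1=\lambda$ and $s_1=\lambda/m$. This is case (3) of Theorem~\ref{thm:main}.
\end{proof}

\section{Limits of Quasi-Einstein SMMS}
\label{sec:limits}

We now take $m$ large and scale so that $\lambda=\mu=1$. In this section and the next, constants $C$ and those implicit in $O(\cdot)$ do not depend on $m$ or on $M$. Let $o$ be a maximum point of $v$, and set
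\[ \phi=-m\log v,\qquad \rho=m^2\kappa,\qquad \omega^2=1+\rho+|\nabla\phi|^2,\qquad \mV=\int_Me^{-\phi}\dvol . \]
By~\eqref{eqn:first_integral}, $\omega$ is a function of $\phi$ alone:
\begin{equation}
\label{eqn:omega}
\omega^2=1+m^2\Bigl(\frac{e^{2\phi/m}}{m-1}-\frac1{m+2}\Bigr),\qquad \frac{d\omega^2}{d\phi}=\frac2m\omega^2+O(1) .
\end{equation}
It follows that $\phi\geq-2$, that $\omega^2\geq1+2\phi$, and that
\begin{equation}
\label{eqn:slow}
|\nabla\omega^{-1}|\leq\omega^{-2}+m^{-1} .
\end{equation}
Also $\phi(o)\leq0$ by~\eqref{eqn:mu}, and $|\nabla v|^2\leq\frac1{m-1}$ by~\eqref{eqn:first_integral}.

\subsection{Local Estimates}

\begin{lem}
\label{lem:local}
For each $k\geq0$,
\begin{gather*}
|\nabla^k\Rm|\leq C_k\omega^{k+2},\qquad |\nabla^{k+1}\phi|\leq C_k\omega^{k+1},\\
|\nabla^kH|\leq C_km\,\omega^k,\qquad |\nabla^k\rho|\leq C_k\rho\,\omega^k .
\end{gather*}
Moreover, along any sequence with $m\to\infty$, a sequence of points stays at bounded distance from $o$ if and only if $\phi$ is bounded along it.
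\end{lem}

\begin{proof}
Since $0\leq H\leq\tau$, we have $|\Rm|\leq C(m^{-1}+\rho)$. By~\eqref{eqn:slow}, $\omega$ changes by at most a bounded factor on $B(x,\frac1{4\omega(x)})$. Multiply lengths by $\omega(x)$, pull back by the exponential map, and use harmonic coordinates. Before rescaling, the equations are
\begin{equation}
\label{eqn:system}
\Ric+\nabla^2\phi=g+\frac1md\phi\otimes d\phi,\qquad \Delta\phi=3-R+\frac1m|\nabla\phi|^2,
\end{equation}
where $R=6c+\frac{m-1}m(\omega^2-1-|\nabla\phi|^2)$. The usual elliptic bootstrap gives the first two estimates. Equation~\eqref{eqn:LH} is then an elliptic system with uniformly bounded coefficients for the bounded tensor $H/m$. This gives the third estimate, and the fourth follows from~\eqref{eqn:grad_kappa}.

By~\eqref{eqn:slow}, $|\nabla\omega|\leq1+\omega^2/m$. So $\omega$ and $\phi$ remain bounded at bounded distance from any point where they are bounded. Conversely, let $\gamma$ be a minimizing geodesic of length $\ell$ from $o$ to a point $x$ with $\phi(x)\leq t$. The curvature is bounded near both ends, so the second variation formula gives $\int_\gamma\Ric(\dot\gamma,\dot\gamma)\leq C(t)$. Integrating~\eqref{eqn:system} along $\gamma$ gives $\ell\leq C(t)+|\nabla\phi|(x)$.
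\end{proof}

\subsection{Noncollapsing}

The following is an analogue of Perelman's no local collapsing theorem~\cite{Perelman1}. The use of Yamabe-type inequalities to prevent collapse of quasi-Einstein metrics goes back to Case~\cite{Case2}. To reach small scales we use test functions which concentrate in the fiber, much as in Bakry's derivation of the sharp Gagliardo--Nirenberg inequalities (see~\cite{BGL}).

\begin{prop}
\label{prop:noncollapse}
If $r\leq v(x)$ and $\rho\leq2r^{-2}$ on $B(x,r)$, then
\[ \Vol B(x,r)\geq C^{-1}\mV r^3 . \]
\end{prop}

\begin{proof}
Let $w=\sqrt{m-1}\,v$ and $N=m+3$. Let $d\sigma$ be the probability measure on $(0,\pi)$ proportional to $\sin^{m-1}\theta\,d\theta$. Consider
\[ X=\bigl(\operatorname{int}M\times(0,\pi),\ g+w^2d\theta^2,\ w^m\dvol\,d\sigma\bigr) . \]
Up to a constant, this is a SMMS with density $(w\sin\theta)^{m-1}$. By~\eqref{eqn:qe} and~\eqref{eqn:mu}, its Bakry--\'Emery Ricci tensor with parameter $m-1$ equals its metric.

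We claim that minimizing curves between points of $X$ stay in $X$. The coordinate $\theta$ is monotone along such a curve, so it suffices to rule out meeting $\partial M$. If the curve does meet $\partial M$, then by Clairaut's relation $\theta$ is constant until it first does so. That part is a geodesic of $M$, and so it arrives transversally. Since $|\nabla w|=1$ on $\partial M$, blowing up at this point gives a line transverse to the edge in the product of $\bR^2$ with a flat wedge of angle less than $\pi$. No such line exists. Hence the completion of $X$ is an essentially nonbranching $CD(1,N)$ space, and (R5) applies.

Let $\chi$ be a Lipschitz function with compact support in $\operatorname{int}M$. Given $\ell=\cosh t\geq1$, set
\[ \Omega=\cosh t-\sinh t\cos\theta,\qquad F=(w\Omega)^{-\frac{m+1}2}\chi,\qquad a=\tfrac{4(N-1)}{N-2} . \]
Integration by parts and~\eqref{eqn:first_integral} give
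\[ \int_M\Bigl(a\bigl|\nabla(w^{-\frac{m+1}2}\chi)\bigr|^2+Nw^{-m-1}\chi^2\Bigr)w^m=\int_M\frac{a|\nabla\chi|^2+R_*\chi^2}w+m(m-1)\int_M\frac{\chi^2}{w^3}, \]
where $R_*=(m-1)(m+4)\kappa-6c-6|\xi|^2\leq2\rho$.

The substitution $\Omega^{-1}=\cosh t+\sinh t\cos\theta'$ satisfies $\sin\theta'=\Omega^{-1}\sin\theta$ and carries $\Omega^{-m}d\sigma$ to $d\sigma$. It yields
\begin{gather*}
\int\Omega^{-m-1}d\sigma=\ell,\qquad \int\Omega^{-N}d\sigma\geq\ell^3,\\
a\int\bigl(\partial_\theta\Omega^{-\frac{m+1}2}\bigr)^2d\sigma=m(m+2)\ell(\ell^2-1) .
\end{gather*}
We insert these into (R5), divide by $\ell^3$, and apply H\"older's inequality. If $\chi$ is supported in $B$, the result is
\[ \frac1{\ell^2}\int_M\frac{a|\nabla\chi|^2+2\rho\chi^2}w+m(m+2)\int_M\frac{\chi^2}{w^3}\geq N\Bigl(\frac{\int_Mw^m}{\ell^3\int_Bw^{-3}}\Bigr)^{\frac2N}\int_M\frac{\chi^2}{w^3} . \]

Take $B=B(x,r)$, $\ell=v(x)/r$ and $\chi=(r-d(x,\cdot))_+$. On $B$ the function $v$ is comparable to $v(x)$ and $|\Rm|\leq Cr^{-2}$. By the Bishop--Gromov inequality, the first term is at most $Cm\int\chi^2w^{-3}$. Therefore
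\[ \Bigl(\frac{\mV r^3}{C\Vol B}\Bigr)^{\frac2N}\leq\frac{m(m+2)+Cm}{(m+3)(m-1)}\leq1+\frac Cm . \]
Raising this to the power $N/2$ proves the claim.
\end{proof}

\subsection{The Limit at the Maximum of the Density}

Suppose from now on that Theorem~\ref{thm:main} is false. We fix a sequence of exceptional spaces with $m\to\infty$. We suppress the index and pass to subsequences freely.

\begin{prop}
\label{prop:center}
The spaces $(M,g,\phi,o)$ converge smoothly either to the Gaussian shrinker on $\bR^3$ or to a finite quotient of the shrinker $S^2\times\bR$. In particular, $\mV$ is bounded away from zero.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:local}, at points within bounded distance of $o$ the pullbacks to small tangent balls subconverge to solutions of $\Ric+\nabla^2\phi=g$. By Theorem~\ref{thm:pinching} these have nonnegative sectional curvature. Any such point is joined to $o$ by a bounded chain of overlapping balls. Hence the same alternative of (R2) holds for all of these limits. In each case we show that there is no collapse.

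\emph{The flat case.} Here $\nabla^2\phi\to g$ on bounded sets. Since $o$ minimizes $\phi$, there is no short geodesic loop at $o$. So the injectivity radius at $o$ is bounded below, and the limit is the Gaussian shrinker.

\emph{The split case.} Here $\rho(o)\to\rho_0>0$. On bounded sets, $H/m-e_1\otimes e_1$ and $\nabla e_1$ tend to zero with all derivatives. The function $\chi=\lp\nabla\phi,e_1\rp$, defined up to sign, satisfies $\nabla\chi-e_1\to0$ in $C^1$.

Let $\Sigma$ be the component of $\{\chi=0\}$ through $o$. On bounded sets it is a smooth surface, its second fundamental form tends to zero, and its curvature is $\frac\rho2+o(1)$. By~\eqref{eqn:grad_kappa}, the function $\log\rho-\phi$ is asymptotically constant along $\Sigma$. As $\phi\geq\phi(o)$, the curvature of $\Sigma$ is eventually at least $\rho_0/5$ within any fixed intrinsic distance of $o$. By Bonnet's theorem, $\Sigma$ is closed and has bounded diameter. By the Gauss--Bonnet theorem, its area is bounded below.

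Flowing $\Sigma$ along $\nabla\chi$ now shows that a ball about $o$ of bounded radius has volume bounded below. So there is a smooth complete limit, and by (R3) it is a quotient of the cylinder.

\emph{The positively curved case.} Here for each $L$ there is an $\eps_L>0$ such that eventually $K_3\geq\eps_L$ on $B(o,L)$. By Theorem~\ref{thm:gap}, the diameters are unbounded. We use the convexity argument of Gromoll and Meyer~\cite{GM}.

The pointed Gromov--Hausdorff limit is a noncompact Alexandrov space of nonnegative curvature. Long segments from its base point subconverge to rays. By Toponogov's theorem, there is an $L$ such that the endpoint of each such segment of length $L$ lies within $L/4$ of the point at distance $L$ on a ray. Fix $r>L+2$ with $(r-L)^{-1}<\eps_{L+1}/4$, and set
\[ f=r-d\bigl(\cdot,\partial B(o,r)\bigr) . \]
Then $f(o)=0$, and eventually $f\geq L/2$ on $\partial B(o,L)$. So $f$ attains its minimum over $\overline{B(o,L)}$ at a point $y$ whose distance from $\partial B(o,L)$ is at least $L/2$.

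Suppose that there is a geodesic loop at $y$ of length less than $L/2$. Along the loop, $f$ has a maximum at an interior parameter. Take a shortest segment from the corresponding point to $\partial B(o,r)$; by the first variation formula it is orthogonal to the loop. Vary this segment by moving its initial point along the loop, using a parallel field multiplied by a linear cutoff. The second variation of length is at most $(r-L)^{-1}-\eps_{L+1}/4<0$. Hence $f$ takes larger values nearby on the loop, a contradiction.

So the injectivity radius at $y$ is bounded below. We obtain a complete noncompact shrinker of positive curvature, which contradicts (R3). Thus this case does not occur.
\end{proof}

\subsection{The Limits Far from the Maximum}

\begin{prop}
\label{prop:bryant}
Let $x$ be a sequence of points such that $\phi(x)\to\infty$ and $\rho(x)\geq\delta\omega(x)^2$ for a fixed $\delta>0$. Then $\bigl(M,\omega(x)^2g,\phi-\phi(x),x\bigr)$ converges smoothly to the Bryant soliton.
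\end{prop}

\begin{proof}
By~\eqref{eqn:slow}, $\omega/\omega(x)\to1$ on bounded sets of the rescaled metric. By~\eqref{eqn:omega}, $v\omega\to\infty$ on these sets. Hence Proposition~\ref{prop:noncollapse} applies there at every fixed rescaled radius, and $\mV$ is bounded below by Proposition~\ref{prop:center}. By Lemma~\ref{lem:local} and~\eqref{eqn:system}, the limit is a complete steady gradient soliton. It is nonflat and noncollapsed at all scales, so (R4) applies.
\end{proof}

In this limit $\rho/\omega(x)^2$ converges to the scalar curvature, and $\rho b_i/(2m\,\omega(x)^2)$ converges to $K_i$. From now on we set
\[ G=\rho e^{-\phi/4}=m^2\kappa v^{m/4} . \]
Apply Lemma~\ref{lem:weight} with $\alpha=1$ and $s=m/4$. Then $\Gamma(p)=s(m-1-s)+2p$, and $p_k,\sigma_2\geq0$. For large $m$ we obtain
\begin{equation}
\label{eqn:G}
\mL\log G-|\nabla\log G|^2\geq\frac18\omega^2-2\rho .
\end{equation}

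\begin{cor}
\label{cor:cylinder}
The limit in Proposition~\ref{prop:center} is a quotient of the cylinder, so that $\rho\to2$ smoothly on bounded sets. Moreover, eventually $\rho\geq1$ on all of $M$.
\end{cor}

\begin{proof}
Let $x$ maximize $G$. By~\eqref{eqn:G}, $\rho(x)\geq\omega(x)^2/16$. Since $Re^{-\phi/4}$ is unbounded on the Bryant soliton, Proposition~\ref{prop:bryant} shows that $\phi(x)$ is bounded. Thus $\rho\geq1/16$ at a point within bounded distance of $o$, and the limit is not flat.

By~\eqref{eqn:grad_kappa} and $H\leq\tau$, the function $\rho$ is nonincreasing along the flow of $-\nabla\phi$. It therefore suffices to bound $\rho$ at critical points of $\phi$. At those with $\phi\geq1$ we have $\rho=\omega^2-1\geq2$, and at the others $\rho\to2$.
\end{proof}

\section{The Classification}
\label{sec:proof}

By Theorem~\ref{thm:gap}, the functions $b_2G$ and $-b_3G$ have positive maxima. They vanish on $\partial M$, so these maxima lie in the interior. We will show that they are attained at bounded distance from $o$.

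\subsection{Locating the Maxima}

\begin{lem}
\label{lem:max}
There is an absolute constant $\eps\in(0,\frac1{16})$ such that the following holds for large $m$. Suppose that $y$ is a maximum point of $-b_3G$, or a maximum point of $b_2G$ at which $h_2\leq4\eps m$. Then $\rho(y)\geq\omega(y)^2/32$.
\end{lem}

\begin{proof}
Let $i=3$ or $i=2$, respectively, and put $b=b_i(y)$. Apply Lemma~\ref{lem:eigenvalue} to $u=1+bG(y)/G$, for which $|\nabla u|\leq C|b|m|\xi|$ at $y$. In both cases, dividing by $b$ gives
\[ \mL\log G-|\nabla\log G|^2\leq-\frac1b\Bigl(Y_i+\sum_{j\neq i}J_j+I\Bigr) . \]
By~\eqref{eqn:Y}, $-Y_i/b\leq\kappa h\tau$. In~\eqref{eqn:J2} and in $I$, the terms without denominators contribute at most $Cm|\xi|^2$.

If $i=3$, all of the quotients have a favorable sign. If $i=2$, so does the quotient in $J_3$. The other two then have denominators at least $\tau/4$, and contribute at most $Cbm|\xi|^2$.

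In either case the right hand side is at most $C(\eps+m^{-1})\omega^2$. The lemma follows from~\eqref{eqn:G}.
\end{proof}

We fix this $\eps$. The remaining difficulty is that $h_2$ might be comparable to $m$ at a point where $\rho\ll\omega^2$. At such a point, \eqref{eqn:grad_kappa} forces the curvature to grow exponentially in $\phi$. The next lemma controls this behavior. For a constant $A>0$, set
\[ W=\lp\nabla\rho,\nabla\phi\rp,\qquad \Psi=W-\eps\rho\omega^2+A\rho^2,\qquad Z=\omega^2e^{\phi/4} . \]

\begin{lem}
\label{lem:fast}
There are constants $A,t_1>0$ and $\delta\in(0,\frac1{32})$ such that, for large $m$, the function $\Psi/Z$ has no positive local maximum at a point where $\phi\geq t_1$ and $\rho\leq\delta\omega^2$.
\end{lem}

\begin{proof}
Let $L=\Delta-\frac{m+2}m\nabla_{\nabla\phi}$ and $L'=L-\frac2m\nabla_{\nabla\phi}$. We use Lemma~\ref{lem:local} and $\rho\geq1$ throughout. By~\eqref{eqn:curvatures}, $\Ric=O(\rho)$ and $\nabla\Ric=O(\rho\omega)$. By~\eqref{eqn:kappa} and~\eqref{eqn:system},
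\begin{gather*}
L\rho=O(\rho^2),\qquad \nabla L\rho=O(\rho^2\omega),\\
\nabla^2\phi=\tfrac1md\phi\otimes d\phi+O(\rho),\qquad L\phi=3-R-\tfrac{m+1}m|\nabla\phi|^2 .
\end{gather*}
The Bochner formula states that
\[ LW=\lp\nabla L\rho,\nabla\phi\rp+\lp\nabla\rho,\nabla L\phi\rp+2\lp\nabla^2\rho,\nabla^2\phi\rp+2\bigl(\Ric+\tfrac{m+2}m\nabla^2\phi\bigr)(\nabla\rho,\nabla\phi) . \]
Up to errors $O(\rho^2\omega^2)$, the four terms on the right are
\[ 0,\qquad-\tfrac{2(m+1)}{m^2}|\nabla\phi|^2W,\qquad\tfrac2m\lp\nabla W,\nabla\phi\rp-\tfrac2{m^2}|\nabla\phi|^2W,\qquad\tfrac{2(m+2)}{m^2}|\nabla\phi|^2W . \]
The multiples of $|\nabla\phi|^2W$ cancel, and hence
\begin{equation}
\label{eqn:LW}
L'W=O(\rho^2\omega^2) .
\end{equation}
Next, $L'\rho=-\frac2mW+O(\rho^2)$ and $L'\phi=-\frac{m+3}m|\nabla\phi|^2+O(\rho)$. Using~\eqref{eqn:omega} and $(\omega^2)''=\frac2m(\omega^2)'$, we find
\begin{equation}
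\label{eqn:Lrho}
L'(\rho\omega^2)=\frac{2\omega^2}m\Bigl(W-\frac{m+1}m\rho|\nabla\phi|^2\Bigr)+O(\rho^2\omega^2) .
\end{equation}

Consider a point where $\Psi>0$, $\phi\geq t_1$ and $\rho\leq\delta\omega^2$. For $t_1$ large we have $|\nabla\phi|^2\geq\frac34\omega^2$, and so $W-\rho|\nabla\phi|^2\leq\Psi$. If $A\delta\leq\eps/2$, then also $W\geq\frac\eps2\rho\omega^2$, and so $|\nabla\rho|\geq\frac\eps2\rho\omega$. For $\delta$ small and $m$ large, it follows that
\[ L'(\rho^2)=2|\nabla\rho|^2+2\rho L'\rho\geq\Bigl(\frac{\eps^2}2-\frac Cm-C\delta\Bigr)\rho^2\omega^2\geq\frac{\eps^2}4\rho^2\omega^2 . \]
Choose $A$ so that $A\eps^2/4$ exceeds the sum of the implicit constants in~\eqref{eqn:LW} and~\eqref{eqn:Lrho}, and then choose $\delta$. We obtain $L'\Psi\geq-\frac2m\omega^2\Psi$.

On the other hand, \eqref{eqn:omega} gives
\[ \frac{L'Z}Z=\Bigl(-\frac3{16}+O(m^{-1}+\omega^{-2})\Bigr)|\nabla\phi|^2+O(\rho)\leq-\frac{\omega^2}{10}, \]
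after decreasing $\delta$ and increasing $t_1$. At a positive local maximum of $\Psi/Z$ we would have $L'\Psi\leq\Psi L'Z/Z\leq-\frac1{10}\omega^2\Psi$. This is a contradiction.
\end{proof}

\begin{prop}
\label{prop:locate}
The maxima of $b_2G$ and of $-b_3G$ are attained at points which stay at bounded distance from $o$.
\end{prop}

\begin{proof}
Let $y$ maximize $-b_3G$, and suppose that $\phi(y)\to\infty$. By Lemma~\ref{lem:max} and Proposition~\ref{prop:bryant}, the rescaled limit at $y$ is the Bryant soliton. But $b_3(y)<0$ forces $K_3=0$ at the base point of the limit, which contradicts (R4).

We turn to $b_2G$. By Corollary~\ref{cor:cylinder}, on bounded sets $\Psi=4A-2\eps\omega^2+o(1)$. We can therefore fix $t_0\geq t_1$ such that, for each $t>t_0$, eventually $\Psi<0$ on $\{t_0\leq\phi\leq t\}$. Define
\[ \Theta=\begin{cases}b_2G&\text{where }\phi\leq t_0,\\ \max\{b_2G,\,2m\Psi/Z\}&\text{where }\phi>t_0 .\end{cases} \]
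The positive part of $\Theta$ is continuous and tends to zero at $\partial M$. Let $y$ maximize $\Theta$. If $\phi(y)$ is bounded, then $\Theta(y)=b_2G(y)$, so $y$ maximizes $b_2G$ and we are done. Suppose then that $\phi(y)\to\infty$.

If $\rho(y)\geq\delta\omega(y)^2$, the rescaled limit at $y$ is the Bryant soliton. We have $b_2G\leq\Theta(y)\leq CmG(y)$ on all of $M$. It follows that $K_2e^{-\phi/4}$ is bounded on the limit, which contradicts (R4).

If $\rho(y)<\delta\omega(y)^2$, then Lemma~\ref{lem:fast} shows that $\Theta(y)=b_2G(y)>2m\Psi/Z(y)$. Thus $y$ maximizes $b_2G$. By~\eqref{eqn:grad_kappa},
\[ W=\frac\rho m\lp(\tau-H)\nabla\phi,\nabla\phi\rp\geq\frac{\rho h_2}m|\nabla\phi|^2 . \]
At $y$ we therefore have
\[ \frac{h_2}m\geq\frac{2\Psi}{\rho\omega^2}\geq\frac32\cdot\frac{h_2}m-2\eps, \]
so that $h_2\leq4\eps m$. Since $\delta<\frac1{32}$, this contradicts Lemma~\ref{lem:max}.
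\end{proof}

\subsection{A Liouville Theorem on the Cylinder}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We continue with the sequence of exceptional spaces, and work on bounded sets about $o$. By Corollary~\ref{cor:cylinder}, $H/m$ converges smoothly to $e_1\otimes e_1$, where $e_1$ is the axial direction of the cylinder. In particular $h_1$ is simple, and $\mL$ converges to $\Delta_\phi=\Delta-\nabla_{\nabla\phi}$. Set
\[ \beta=H^\perp-1,\qquad E=|\beta|+|\nabla\beta| . \]
The eigenvalues of $\beta$ are $b_2$ and $b_3$. We have $E=o(m)$, $\xi=O(m^{-1})$ and $\eta_1=O(1)$, where the constants may now depend on the bounded set.

We compute $\mL\beta$ from~\eqref{eqn:block}. For $a,a'\in\{2,3\}$, equation~\eqref{eqn:codazzi} and $\nabla h_1=-\nabla\tr\beta$ give
\begin{align*}
\nabla_{a'}H_{1a}&=\nabla_1\beta_{aa'}+\eta_1H_{aa'}=\eta_1\delta_{aa'}+O(E),\\
\nabla_1H_{1a}&=\nabla_ah_1+h_1b_a\xi_a=O(E) .
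\end{align*}
So the term subtracted in~\eqref{eqn:block} equals
\[ \frac{2\eta_1^2}{b_1}\delta_{aa'}+O\Bigl(\frac{E+E^2}m\Bigr)=2b_1\xi_1^2\delta_{aa'}+o(1)E . \]
On the other hand, \eqref{eqn:LH} gives
\[ (\mL H)_{aa'}=Y_{aa'}+2b_1\xi_1^2\delta_{aa'}+o(1)E . \]
Finally, \eqref{eqn:Y} and $\rho\to2$ show that $Y_2$ and $-Y_3$ both equal $2(b_2-b_3)+o(1)E$. Writing $\beta_0$ for the tracefree part of $\beta$, we conclude that
\begin{equation}
\label{eqn:linear}
|\mL\beta-4\beta_0|\leq o(1)\bigl(|\beta|+|\nabla\beta|\bigr) .
\end{equation}

Let $\Lambda>0$ be the larger of $\max b_2G$ and $\max(-b_3G)$. Since $b_3\leq b_2$ and $\rho\geq1$, we have $|\beta|\leq2\Lambda e^{\phi/4}$. By~\eqref{eqn:linear} and interior $W^{2,p}$ estimates, $\beta/\Lambda$ subconverges in $C^1_{\mathrm{loc}}$ to a solution $\beta^\infty$ of
\[ \Delta_\phi\beta^\infty=4\beta^\infty_0,\qquad|\beta^\infty|\leq2e^{\phi/4} . \]
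By Proposition~\ref{prop:locate}, the maximum defining $\Lambda$ is attained within a bounded set, so $\beta^\infty\not\equiv0$.

The bound on $\beta^\infty$ places it in $L^2(e^{-\phi}\dvol)$. Integrating by parts with a cutoff function gives
\[ \int\bigl(|\nabla\beta^\infty|^2+4|\beta^\infty_0|^2\bigr)e^{-\phi}\dvol=0 . \]
Hence $\beta^\infty$ is a nonzero constant multiple of the identity. If the constant is positive, then eventually $b_3>0$ on any given bounded set. If it is negative, then eventually $b_2<0$ there. However, by Proposition~\ref{prop:locate} some fixed bounded set contains both a point where $b_3<0$ and a point where $b_2>0$. This contradiction completes the proof.
\end{proof}

\section{Examples}
\label{sec:examples}

\subsection{Einstein Warped Products}

\begin{proof}[Proof of Corollary~\ref{cor:einstein}]
The base of an Einstein warped product satisfies~\eqref{eqn:qe}, so the first claim is immediate from Theorem~\ref{thm:main}.

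For the second claim, note that the principal isotropy group $SO(m)$ acts irreducibly on the tangent space of the orbit and trivially on a complement. Its fixed point set is a totally geodesic three-sphere, half of which is the orbit space $B^3$. An invariant metric therefore has the form $g+v^2g_{S^m}$, with $v=0$ and $|\nabla v|=1$ on $\partial B^3$. If it is Einstein, then $(B^3,g,v^m\dvol)$ is a compact quasi-Einstein SMMS. The ball is not a quotient of $S^2\times[-\ell,\ell]$, so it is the hemisphere. Hence the metric on $S^{m+3}$ is round.
\end{proof}

\subsection{Singular and Exceptional Solutions}

\begin{example}
\label{ex:cone}
For each $m>1$, the SMMS
\[ \Bigl((0,\pi)\times S^2,\ dt^2+\frac{\sin^2t}{m+1}\,g_{S^2},\ \sin^mt\,\dvol\Bigr) \]
is quasi-Einstein with $\lambda=m+2$, and it has two cone points. Its normalized curvature has eigenvalues $(m,1,1)$. Thus $K_2=K_3=\frac\lambda{m+2}$, which is exactly the threshold in Theorem~\ref{thm:gap}. After rescaling so that $\lambda=1$, these spaces converge to $S^2\times\bR$ as $m\to\infty$. In particular, Theorem~\ref{thm:main} fails for every $m$ if isolated cone points are allowed.
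\end{example}

\begin{example}
For integers $2\leq m\leq6$, B\"ohm's Einstein metrics~\cite{Bohm} on $S^3\times S^m$ and $S^{m+3}$ give infinitely many exceptional spaces, which accumulate at Example~\ref{ex:cone}. Nonround $SO(3)\times SO(m+1)$-invariant Einstein metrics on $S^{m+3}$ were constructed for $m=7$ by Nienhaus and Wink~\cite{NienhausWink}, for $m=9$ by Buttsworth and Hodgkinson~\cite{BH}, and for $m=8,9,10$ by Wang~\cite{Wang}. Their orbit spaces under $SO(m+1)$ are exceptional. Corollary~\ref{cor:einstein} shows that this series of examples must terminate, even if the $SO(3)$ symmetry is dropped.
\end{example}

It would be interesting to determine the optimal value of $m_0$, and to know whether every exceptional space with $m>1$ is locally rotationally symmetric.

\end{document}
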